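# Topological classification of carpet-free boundaries of hyperbolic groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** We classify up to homeomorphism those Gromov boundaries of virtually torsion-free hyperbolic groups which have dimension at most 1 and contain no Sierpiński curve. The classification is algebraic. It rests on a rigidity theorem: the topology of such a boundary determines each rigid vertex group of the JSJ splitting, together with its edge groups, up to commensurability. Along the way we extend Leighton's common covering theorem to all these groups. For reflection trees of graphs the classification becomes a finite combinatorial test, which solves a problem of Świątkowski.

## 1. Introduction.

By a theorem of Kapovich and Kleiner [KK], a connected 1-dimensional Gromov boundary without local cut points is the Sierpiński curve or the Menger curve. At the opposite extreme lie the reflection trees of graphs $\mathcal X^r(X)$, which Świątkowski [Sw] realized as boundaries of Coxeter groups. He left their topological classification as an open problem. Hoda and Świątkowski [HS] characterized the groups whose boundaries are more general trees of graphs, and pointed out that many further spaces arise when the rigid JSJ factors split in turn.

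Call a boundary *carpet-free* if it has dimension at most 1 and contains no Sierpiński curve. In this paper we classify the carpet-free boundaries of virtually torsion-free hyperbolic groups.

Passing to a finite index subgroup does not change the boundary, so we work with torsion-free groups. Let $\mathcal C$ be the class of hyperbolic groups obtained from the trivial group by finitely many amalgams and HNN extensions over trivial or infinite cyclic subgroups. These are exactly the torsion-free hyperbolic groups with carpet-free boundary (Proposition 2.3). By [CaM], they are also those whose boundary has conformal dimension at most 1. The class contains all hyperbolic limit groups.

By [MS], two hyperbolic groups with infinitely many ends have homeomorphic boundaries if and only if the boundaries of their one-ended factors represent the same set of homeomorphism types. The circle corresponds to closed surface groups. So let $G\in\mathcal C$ be one-ended and not a surface group, and let $T$ be its JSJ tree [Bo]. Each edge $e$ joins an *axial* vertex, which has cyclic stabilizer and finite valence, to a *hanging* or a *rigid* vertex. The limit set $L_e$ of the stabilizer of $e$ is a pair of points.

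An *arrow* is a pair $(e,\xi)$ with $\xi\in L_e$. The two arrows on one edge are *opposite*. Arrows with the same $\xi$ are *parallel*. For a hanging vertex $v$, the set $\partial G_v$ is a cyclically ordered Cantor set whose gaps are bounded by the pairs $L_e$ with $e$ at $v$. Two arrows at $v$ are *coherent* if their points are both left ends or both right ends of gaps.

**1.1 Theorem.** *Let $G,G'\in\mathcal C$ be one-ended and not surface groups, with JSJ trees $T,T'$. Then $\partial G\cong\partial G'$ if and only if the arrows of $T$ and $T'$ can be coloured, invariantly under $G$ and $G'$, so that some colour occurs in both trees and any arrows $\alpha$ of $T$ and $\alpha'$ of $T'$ of equal colour satisfy the following.*

- (m1) *The arrows opposite to $\alpha$ and $\alpha'$ have equal colours.*
- (m2) *Each colour occurs equally often among the arrows parallel to $\alpha$ and among those parallel to $\alpha'$.*
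- (m3) *The non-axial vertices $v,v'$ of $\alpha,\alpha'$ are both hanging or both rigid. If they are hanging, the same colours occur among the arrows coherent with $\alpha$ as among those coherent with $\alpha'$.*
- (m4) *If $v,v'$ are rigid, some isomorphism between finite index subgroups of $G_v$ and $G'_{v'}$ induces, through its boundary map, a colour preserving bijection from the arrows at $v$ to the arrows at $v'$ which sends $\alpha$ to $\alpha'$.*

There are finitely many orbits of arrows, so only finitely many colourings need to be considered. The substance of the theorem is the necessity of (m4), which comes from the next result.

A *line pattern* for $G$ is a union of finitely many $G$-orbits of *lines*, that is, fixed point pairs of nontrivial elements. A family of closed subsets $\Lambda\subset\partial G$ is *inseparable* if the following holds for every $F\subset\partial G$ with $|F|\le2$: a continuous function $\partial G\setminus F\to\{0,1\}$ which is constant on each $\Lambda\setminus F$ is constant. The pairs $L_e$ at a rigid vertex $v$ form an inseparable line pattern for $G_v$.

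**1.2 Theorem.** *Let $G\in\mathcal C$ be non-cyclic, with an inseparable line pattern $\mathcal L$. Let $G'$ be a torsion-free hyperbolic group with a line pattern $\mathcal L'$. Then every homeomorphism $(\partial G,\mathcal L)\to(\partial G',\mathcal L')$ is a uniform limit of such homeomorphisms induced by isomorphisms between finite index subgroups of $G$ and $G'$.*

One half of the proof also gives the following.

**1.3 Theorem.** *Two finite connected simplicial complexes with isomorphic universal covers, and with fundamental groups virtually in $\mathcal C$, have isomorphic finite covers.*

Finally, for the spaces of [Sw] we make Theorem 1.1 explicit in Theorem 8.2, and obtain this consequence.

**1.4 Theorem.** *There is an algorithm which, given finite graphs $X$ and $X'$, decides whether $\mathcal X^r(X)\cong\mathcal X^r(X')$.*

**Remarks.**

(1) Cashen and Martin [CMar] reduced the homeomorphism problem for connected Gromov boundaries to a relative problem for the rigid vertex groups. The colourings in Theorem 1.1 are a version of their reduction. Our contribution is the solution of the relative problem in the class $\mathcal C$.

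(2) For free groups, rigidity of line patterns is due to Cashen and Macura [CMac], and the step to commensurability to Woodhouse [Wo] and Shepherd–Woodhouse [SW]. For closed surface groups rigidity goes back to [KK]; see also [TT]. Related questions for Kleinian groups are studied in [HL]. Theorem 1.3 was proved for graphs by Leighton [Le]; for the virtually free case see [BK] and [BS]. Dani and Thomas [DT] classified the boundaries of the Coxeter groups of Section 8 when the graph contains no subdivided $K_4$.

(3) We do not treat boundaries containing Sierpiński curves, and we do not claim an algorithm for testing (m4) in the whole class $\mathcal C$.

The paper is organized as follows. Section 2 collects facts about splittings. In Section 3 we state the Model Theorem, which says that pattern preserving homeomorphisms act on a locally finite graph. Section 4 constructs invariant free splittings from cuts of minimal cost, and Section 5 proves the Model Theorem. Section 6 shows that two lattices acting on such a graph are commensurable after a small conjugation. Theorems 1.1 and 1.2 are deduced in Section 7, and Section 8 deals with reflection trees of graphs.

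## 2. Hierarchies, splittings and boundaries.

We identify the boundary of a quasiconvex subgroup with its limit set. We freely use the convergence property: if $\gamma_n\to\xi$ and $\gamma_n^{-1}\to b$, then $\gamma_n\to\xi$ uniformly on compact subsets of $\partial G\setminus\{b\}$. A family of sets is *null* if for each $\epsilon>0$ only finitely many of them have diameter greater than $\epsilon$. The translates of the limit set of a quasiconvex subgroup form a null family. Distinct lines are disjoint.

*Hierarchies.*

The trivial group has *height* 0. A group has height at most $h+1$ if it is the fundamental group of a finite graph of groups with trivial or infinite cyclic edge groups and with vertex groups of height at most $h$. Thus $\mathcal C$ consists of the hyperbolic groups of finite height. We use two known results about $G\in\mathcal C$.

- (h1) Every finitely generated subgroup of $G$ is quasiconvex [BW].
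- (h2) $G$ is virtually special, and hence *omnipotent* ([Wi], Theorems 13.3 and 14.26). That is, let $c_1,\dots,c_k$ be nontrivial elements, no two of which have conjugate nontrivial powers. Then there is $K$ such that, for all positive integers $n_i$, some finite quotient of $G$ gives each $c_i$ the order $Kn_i$.

Restricting the splittings to minimal subtrees shows that a finitely generated subgroup of $G$ has no greater height than $G$. Our inductions are on the *complexity* of $G$, which is the pair (height, minimal number of generators), ordered lexicographically. By Grushko's theorem, a proper free factor has smaller complexity.

*Splittings.*

A *splitting* of $G$ is a minimal action without inversions on a tree $T$ with at least one edge, with trivial or cyclic edge stabilizers. The following facts are standard; see [Bo], Section 1.

- (s1) Each edge $e$ divides $\partial G$ into two closed *halves*, which meet in $L_e=\partial G_e$. For each $\epsilon>0$, only finitely many edges have both halves of diameter greater than $\epsilon$.
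- (s2) For an edge $e$ at a vertex $v$, let the *branch* $B_e$ be the half facing away from $v$. The branches at $v$ form a null family, $B_e\cap\partial G_v=L_e$, and the open sets $B_e\setminus L_e$ partition $\partial G\setminus\partial G_v$.
- (s3) Say that a set *crosses* $e$ if it meets both halves outside $L_e$. Let $\Lambda$ be the limit set of a quasiconvex subgroup $H$. If $H$ fixes a vertex, $\Lambda$ crosses no edge. Otherwise the edges crossed by $\Lambda$ form the minimal $H$-invariant subtree $T_\Lambda$. This subtree has no leaves, its quotient by $H$ is finite, and the points of $\partial G$ defined by its ends are dense in $\Lambda$.

Now let $G$ be one-ended and not a surface group. We use the following properties of its JSJ tree $T$ ([Bo], Theorem 5.28 and its proof; see also [CMar], Theorem 2.11).

- (j1) Homeomorphisms between boundaries induce isomorphisms of JSJ trees, which respect vertex types, halves and the sets $\partial G_v$. Distinct axial vertices have disjoint limit pairs, and the branches at a non-axial vertex are pairwise disjoint. The points lying in no $\partial G_v$ correspond bijectively to the ends of $T$.
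- (j2) If $v$ is hanging, $G_v$ is the fundamental group of a compact surface, and the edge groups at $v$ are the boundary subgroups. Collapsing each branch at $v$ to a point gives a map $\pi$ of $\partial G$ onto a circle. The two sides of the point $\pi(B_e)$ lead to the two different points of $L_e$.
- (j3) If $v$ is rigid and $|F|\le2$, then $\partial G_v\setminus F$ lies in one component of $\partial G\setminus F$.

**2.1 Lemma.** *If $G\in\mathcal C$, the vertex groups of its JSJ tree have smaller height than $G$.*

**Proof:** Axial and hanging vertex groups are free, and $G$ is not. By (j3) and (s3), a rigid vertex group fixes a vertex in every splitting of $G$, in particular in one which realizes the height. ∎

**2.2 Lemma.** *For a rigid vertex $v$, the pairs $L_e$ with $e$ at $v$ form an inseparable line pattern for $G_v$.*

**Proof:** Let $f:\partial G_v\setminus F\to\{0,1\}$ be continuous and constant on each $L_e\setminus F$. Extend it to $\partial G\setminus F$ so that it is constant on each $B_e\setminus F$. The branches are closed and form a null family, so the extension is continuous. By (j3), $f$ is constant. ∎

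**2.3 Proposition.** *A torsion-free hyperbolic group belongs to $\mathcal C$ if and only if its boundary is carpet-free.*

**Proof:** A group in $\mathcal C$ has a classifying space of dimension at most 2, so its boundary has dimension at most 1 by [BM]. No two points separate a Sierpiński curve, so a copy of this curve in the boundary crosses no edge of a splitting. Orient each edge towards the half containing the copy. By (s1) there is no infinite directed ray, so the copy lies in some $\partial G_v$. Induction on the height gives a contradiction.

Conversely, by [LT], Corollary 2.7, repeated splitting of a torsion-free hyperbolic group terminates in quasiconvex subgroups which are either trivial, or one-ended without cyclic splittings. If $\dim\partial G\le1$, a subgroup of the second kind has the Sierpiński or the Menger curve as its boundary [KK]. Both contain the Sierpiński curve. ∎

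## 3. Models and the control relation.

Throughout Sections 3–5, $G\in\mathcal C$ is non-cyclic, and $\mathcal G\supset G$ is a group acting on $\partial G$ by homeomorphisms. The action extends that of $G$ and need not be faithful.

**3.1 Definition.** A *$\mathcal G$-graph* is a locally finite graph $\Theta$, possibly empty or disconnected, with an action of $\mathcal G$ satisfying the following conditions.

- $G$ acts freely on the vertices, with finitely many orbits.
- The stabilizer $G_D$ of each component $D$ is non-cyclic. By (h1), $D$ is then hyperbolic and $\partial D=\partial G_D$ is a perfect subset of $\partial G$.
- For $g\in\mathcal G$, the boundary map of $g:D\to gD$ is the restriction of the given action of $g$ on $\partial G$.

A nonempty connected $\mathcal G$-graph is a *model* for $\mathcal G$.

Given a $\mathcal G$-graph $\Theta$ and a $\mathcal G$-invariant line pattern $\mathcal L$, the *members* are the lines of $\mathcal L$ and the components of $\Theta$. When we treat a component $D$ as a subset of $\partial G$, we mean $\partial D$. The members form a null family.

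**3.2 Theorem (Model Theorem).** *If the family of members is inseparable, then $\mathcal G$ has a model.*

We need only the case $\Theta=\emptyset$, but the induction produces nonempty graphs. Until the end of Section 5 we fix $\Theta$ and $\mathcal L$ as in the theorem.

*Bounded groups.*

Let $D$ be a component of a $\mathcal G$-graph, and $g_n$ a sequence of automorphisms of $D$. If the images of a vertex stay bounded, a subsequence converges uniformly on $\partial D$ to a homeomorphism. Otherwise a subsequence *collapses*, meaning that it converges to a constant at all but at most one point of $\partial D$.

A group acting on $D$ is *bounded* if it contains no collapsing sequence, or equivalently if it has finite orbits in $D$. Under a bounded group, the images of any subset of $\partial D$ with at least two points have diameters bounded away from 0. A group is bounded if it preserves each of two disjoint closed subsets of $\partial D$ having at least two points.

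*Control.*

Let $s,t,u$ be elements of $\mathcal G$-sets. We call $s$ *tame* if $\mathcal Gs$ is a finite union of $G$-orbits. We say that $s$ *controls* $t$ if the orbit of $t$ under the stabilizer $\mathcal G_s$ is finite. The following are immediate.

- (c1) If $s$ controls $t$ and the pair $(s,t)$ controls $u$, then $s$ controls $u$. In particular, control is transitive.
- (c2) If $s$ is tame and controls $t$, then $(s,t)$ and $t$ are tame.
- (c3) If $(s,t)$ is tame and $G_t$ is trivial, then $t$ controls $s$.

A *site* is a pair $(P,Q)$ of disjoint closed subsets of $\partial G$, each with at least two points. By the convergence property, its stabilizer in $G$ is trivial. Hence control is an equivalence relation on tame sites.

**3.3 Lemma.** *If a tame site $s$ controls every element of $\mathcal Gs$, then $\mathcal G$ has a model.*

**Proof:** Take $\mathcal Gs$ as the vertex set. Choose finitely many pairs of vertices whose $G$-translates make it a connected graph, and take all their $\mathcal G$-translates as edges. By (c2) there are finitely many $G$-orbits of edges, so the graph is locally finite.

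By the convergence property, vertices $(P_n,Q_n)$ converge to $\xi\in\partial G$ if and only if each neighbourhood of $\xi$ contains $P_n$ or $Q_n$ for all large $n$. This condition is preserved by homeomorphisms. So the action on the graph induces the given action on $\partial G$. ∎

**3.4 Lemma.** *Suppose that $\mathcal G$ acts on the tree of a splitting of $G$, compatibly with the halves. Let $\Lambda$ be a member, and let $s=(P,Q)$ be a site in which $P$ and $Q$ are halves of edges of $T_\Lambda$. Then $s$ is tame and controls every edge of $T_\Lambda$.*

**Proof:** Only finitely many members meet both $P$ and $Q$, so $s$ controls $\Lambda$. By (s1), it controls the edges defining $P$ and $Q$.

If $\Lambda$ is a line, $T_\Lambda$ is a bi-infinite path, so $s$ controls all its edges. There are finitely many $G$-orbits of lines with two marked edges at a given distance on their paths, so $s$ is tame.

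Let $\Lambda$ be a component $D$. Both halves of an edge of $T_\Lambda$ meet $\partial D$ in infinite sets. By (s1), this edge has a finite orbit under any subgroup of $\mathcal G_D$ which is bounded on $D$. This applies to the stabilizer of $(s,D)$, so $s$ controls the edges of $T_\Lambda$. It also applies to the stabilizer of a vertex $x\in D$. Thus the tame element $x$ controls $s$, and $s$ is tame. ∎

## 4. Cuts of minimal cost.

In this section $G$ has infinitely many ends. We construct a free splitting of $G$ on which $\mathcal G$ acts.

*Limits of two-valued functions.*

Fix a Cayley graph of $G$, with word length $|\cdot|$ and Gromov product $(\cdot|\cdot)$ based at 1. Fix also five distinct points $a_i\in\partial G$. For $f:\partial G\to\{0,1\}$, let $\hat f(\gamma)$ be the majority value of $f$ at the points $\gamma a_i$. Let $\tau(f)$ be the set of $\gamma\in G$ having a neighbour with a different value of $\hat f$. Then $\tau(f\circ\gamma)=\gamma^{-1}\tau(f)$.

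(t1) *If $f$ is constant near $\eta\in\partial G$, then $\hat f$ has the same value near $\eta$.* This follows from the convergence property.

(t2) *Let $f_n$ be continuous outside the closure of $\tau(f_n)$, with $1\in\tau(f_n)$. Let $F$, with $|F|\le2$, contain all accumulation points in $\partial G$ of sequences $z_n\in\tau(f_n)$. Then a subsequence of $f_n$ converges locally uniformly on $\partial G\setminus F$ to a non-constant function.*

Indeed, pass to a subsequence which converges at all the points $\gamma a_i$. A point $\eta\notin F$ has an open neighbourhood in $G\cup\partial G$ which misses $\tau(f_n)$ for large $n$. Any two vertices in a suitable smaller neighbourhood are joined by a geodesic in the first one. So $\hat f_n$ is constant on the smaller neighbourhood, and by (t1) $f_n$ has the same value there. This gives the convergence. The limit of $\hat f_n$ takes both values. Hence the limit of $f_n$ takes each value at three points $\gamma a_i$, one of which is outside $F$.

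Call $x$ an *$n$-peak* of a set $\tau\subset G$ if $x\in\tau$ and no $y\in\tau$ satisfies both $|y|>|x|$ and $(x|y)\ge|x|-n$.

(t3) *If $\gamma_n$ is an $n$-peak of $\tau_n$ and $\gamma_n^{-1}\to b\in\partial G$, then sequences $z_n\in\gamma_n^{-1}\tau_n$ accumulate in $\partial G$ only at $b$.*

Indeed, for $y\in\tau_n$ and $z=\gamma_n^{-1}y$ we have
$$(z|\gamma_n^{-1})=|\gamma_n|-(\gamma_n|y)=\tfrac12\big(|z|+|\gamma_n|-|y|\big)\ge\min(n,|z|/2).$$

**4.1 Lemma.** *Let $f:\partial G\setminus\{\xi\}\to\{0,1\}$ be continuous. Suppose that $\xi$ has a neighbourhood $N$ such that $f$ is constant on $(\Lambda\cap N)\setminus\{\xi\}$ for every member $\Lambda$. Then $f$ extends continuously to $\xi$.*

**Proof:** Suppose not, and give $f$ any value at $\xi$. By (t1), the set $\tau=\tau(f)$ accumulates at $\xi$ and nowhere else. We find $\gamma_n\in\tau$ with $\gamma_n\to\xi$ and $\gamma_n^{-1}\to b$, such that (t2) applies to $f\circ\gamma_n$ with $b\in F$.

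If $\tau$ lies in a bounded neighbourhood of a ray from 1 to $\xi$, take any sequence in $\tau$ tending to $\xi$. After passing to a subsequence, put $F=\{b,\lim\gamma_n^{-1}\xi\}$.

Otherwise $|x|-(x|\xi)$ is unbounded on $\tau$. Fix $n$ and start with $x_0\in\tau$. As long as $x_i$ is not an $n$-peak, let $x_{i+1}$ be an element witnessing this. If the process never stops, then $x_i\to\xi$ and $(x_i|x_{i+1})\ge|x_0|+i-n$. Summing a geometric series in a visual metric gives $(x_0|\xi)\ge|x_0|-n-C$, where $C$ depends only on the Cayley graph. So for suitable $x_0$ the process stops at an $n$-peak $\gamma_n$ with $|\gamma_n|\ge n$. After passing to a subsequence, (t3) allows us to take $F=\{b\}$.

In both cases, (t2) and inseparability give a member $\Lambda$ and points $p,q\in\Lambda\setminus F$ with $f(\gamma_np)\ne f(\gamma_nq)$ for all large $n$ in a subsequence. But these two points lie in the member $\gamma_n\Lambda$, and eventually in $N\setminus\{\xi\}$. This is a contradiction. ∎

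*The cost of a cut.*

A *cut* is a nonempty proper clopen subset of $\partial G$. Let $U$ be any clopen set. For a line $\Lambda\in\mathcal L$, put $c_\Lambda(U)=1$ if $U$ contains exactly one of its points, and $c_\Lambda(U)=0$ otherwise. For a component $D$, put
$$c_D(U)=3\min|\delta S|.$$
The minimum is over the vertex sets $S\subset D$ with finite edge boundary $\delta S$ and with accumulation set $\partial S=U\cap\partial D$.

The *cost* $c(U)$ is the sum of these numbers over all members. It is finite because the members form a null family. It is invariant under $\mathcal G$ and under taking complements, and
$$c(U\cap V)+c(U\cup V)\le c(U)+c(V).$$

A cut of cost at most 2 would split no component and at most two lines. Removing one point from each of these lines would contradict inseparability. So the minimal cost $\kappa$ of a cut is at least 3. Call the cuts of cost $\kappa$ *minimal*.

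**4.2 Lemma.** *There are finitely many $G$-orbits of minimal cuts.*

**Proof:** Suppose that $U_n$ are minimal cuts in distinct orbits, with characteristic functions $f_n$. The set $\tau(f_n)$ is finite and nonempty, and it determines $U_n$ up to finitely many choices. So its diameter tends to infinity. Translate $U_n$ so that $1\in\tau(f_n)$, take $\gamma_n\in\tau(f_n)$ of maximal length, and replace $U_n$ by $\gamma_n^{-1}U_n$. By (t3) and (t2), we may assume that $f_n$ converges locally uniformly, off one point $\xi$, to a non-constant function $f$.

The function $f$ is non-constant on at most $\kappa$ members. For each component $D$ among these, choose $S_n\subset D$ realizing $c_D(U_n)$. After passing to a subsequence, $S_n$ converges pointwise to a set $S$, we have $\delta S\subset\delta S_n$, and the remaining edges of $\delta S_n$ converge to finitely many points of $\partial D$. Thus $f$ agrees with the characteristic function of $\partial S$ outside a finite subset of $\partial D$. Since $\partial D$ is perfect, they agree on $\partial D\setminus\{\xi\}$. Therefore Lemma 4.1 applies, and $f$ extends to the characteristic function of a cut $V$.

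The symmetric differences $V_n=U_n\triangle V$ shrink to $\xi$, and they are cuts for large $n$. For large $n$ we claim that
$$c_\Lambda(U_n)\ge c_\Lambda(V)+c_\Lambda(V_n)$$
for every member $\Lambda$, except possibly a line containing $\xi$. If $V$ does not split $\Lambda$, this is an equality. If $\Lambda$ is one of the finitely many lines split by $V$ and $\xi\notin\Lambda$, then $V_n$ misses $\Lambda$. If $\Lambda$ is a component split by $V$, the claim follows from $|\delta S_n|=|\delta S|+|\delta(S\triangle S_n)|$.

At most one line contains $\xi$. Hence $\kappa\ge c(V)+c(V_n)-2\ge2\kappa-2$, which contradicts $\kappa\ge3$. ∎

**4.3 Proposition.** *$G$ has a splitting with trivial edge groups on which $\mathcal G$ acts compatibly with the halves. Distinct oriented edges determine distinct halves.*

**Proof:** We use the uncrossing argument of [Kr]. Two cuts $U,V$ *cross* if all four corners $U\cap V$, $U\cap V^c$, $U^c\cap V$, $U^c\cap V^c$ are nonempty. By Lemma 4.2 and the convergence property, only finitely many minimal cuts have both sides of diameter greater than a given $\epsilon$. So the number $\mu(U)$ of minimal cuts crossing a cut $U$ is finite. Likewise, only finitely many minimal cuts lie between two given ones.

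If minimal cuts $U,V$ cross, then $U\cap V$ and $U^c\cap V^c$ are minimal too. A cut crossing neither $U$ nor $V$ has a side inside one corner, so it crosses no corner. A cut crossing just one of $U,V$ crosses at most one of two opposite corners. Finally, $U$ crosses $V$ but no corner. Hence
$$\mu(U\cap V)+\mu(U^c\cap V^c)<\mu(U)+\mu(V).$$
It follows that the minimal cuts with the least value of $\mu$ do not cross each other. They are therefore the oriented edges of a tree ([DD], Section II.1). The group $\mathcal G$ acts on this tree, and $G$ acts with trivial edge stabilizers.

For such a cut $U$, a high power of any element with attracting point in $U$ and repelling point in $U^c$ maps $U$ properly into itself. Thus every edge lies on an axis, and the action is minimal. Conversely, an element mapping $U$ properly into itself has its attracting point in $U$. Hence the halves of the edge are $U$ and $U^c$. ∎

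## 5. The proof of the Model Theorem.

We first deal with surface pieces.

**5.1 Lemma.** *Consider one of the following situations.*

- (a) *$v$ is a hanging vertex of the JSJ tree, $\pi:\partial G\to S^1$ is as in* (j2), *and a subgroup $U\le\mathcal G_v$ fixes two edges at $v$.*
- (b) *$G$ is a closed surface group, $\pi$ is the identity of $\partial G=S^1$, and a subgroup $U\le\mathcal G$ fixes three points.*

*If $U$ preserves the orientation of $S^1$, then it acts trivially on $S^1$.*

**Proof:** Otherwise let $I$ be a component of the complement of the fixed set of $U$, with endpoints $x\ne y$. The frontier of $\pi^{-1}(I)$ consists of a point $x'$ over $x$ and a point $y'$ over $y$. Let $O$ be the complement of the closure of $\pi^{-1}(I)$. By inseparability, some member $\Lambda$ meets both $\pi^{-1}(I)$ and $O$.

For each $q\in O$, the closure of $Uq$ misses $x'$ or $y'$. Indeed, $Uq$ lies either in one fibre of $\pi$, or over another component $J$ of the complement of the fixed set. The assertion is clear unless $J$ has endpoints $x$ and $y$. In that case we are in situation (a), both $x$ and $y$ are images of branches, and (j2) applies.

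If $\Lambda$ is a line, write it as $\{p_1,q_1\}$ with $q_1\in O$. If $\Lambda$ is a component, it meets both open sets in infinite sets. Choose then distinct $p_1,p_2\in\Lambda\cap\pi^{-1}(I)$, and distinct $q_1,q_2\in\Lambda\cap O$ whose orbit closures miss the same one of $x',y'$. In either case we may assume that the missed point is $y'$.

Since $U$ fixes no point of $I$, there are $g_n\in U$ with $g_np_i\to y'$ for each $i$. The points $g_nq_i$ stay away from $y'$. So the diameters of the members $g_n\Lambda$ are bounded below, and we may assume that these members all coincide. For a line this is absurd, as $g_np_1$ takes infinitely many values. For a component, no subsequence of the automorphisms $g_1^{-1}g_n$ can collapse or converge to a homeomorphism, which is also absurd. ∎

**Proof of Theorem 3.2:** We use induction on the complexity of $G$. In each case we produce a site as in Lemma 3.3.

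**Case 1:** *$G$ is a closed surface group.*

Suppose first that some component $D$ has $\partial D=S^1$, and let $x\in D$. The stabilizer of $x$ in $\mathrm{Aut}(D)$ is profinite. Compact groups of circle homeomorphisms are conjugate into $O(2)$, so this stabilizer acts on $S^1$ through a finite group. Thus $x$ controls all sites. By (c2) and (c3), any site is tame and controls $x$, and hence it controls all sites.

Otherwise we find a tame site $s$ consisting of two pairs of points. If $\Theta$ has a component $D$, take the endpoints of two gaps of the Cantor set $\partial D$. The gaps form a null family, so a vertex of $D$ controls $s$. If $\Theta$ is empty, inseparability provides two lines which separate each other in $S^1$. There are finitely many $G$-orbits of such pairs of lines, so they form a tame site. By Lemma 5.1, $\mathcal G_s$ acts on $S^1$ through a finite group, and $s$ controls all sites.

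**Case 2:** *$G$ is one-ended and not a surface group.*

The group $\mathcal G$ acts on the JSJ tree $T$. A *turn* is a pair of distinct edges $e,e'$ at a non-axial vertex $v$. We identify it with the site $(B_e,B_{e'})$.

A turn at $v$ controls all edges at $v$. For hanging $v$ this follows from Lemma 5.1. For rigid $v$, Lemmas 2.1 and 2.2 and the inductive assumption give a model for the action of $\mathcal G_v$ on $\partial G_v$. The stabilizer of the turn preserves $L_e$ and $L_{e'}$, so it is bounded on this model. Hence it has finite orbits in the null family of the pairs at $v$.

By inseparability, some member $\Lambda$ crosses an edge. Let $s$ be a turn in $T_\Lambda$; it is tame by Lemma 3.4. Call a non-axial vertex *full* if $s$ controls all edges at it. A vertex is full as soon as $s$ controls two of its edges, so full vertices exist.

Suppose that an axial vertex $a$ has both full and non-full neighbours. Apply inseparability with $F=\partial G_a$. We get a member $\Lambda'$ crossing an edge $[a,u]$ with $u$ full and an edge $[a,w]$ with $w$ not full. The tree $T_{\Lambda'}$ has no leaves, so it contains a turn at $u$ and a turn at $w$. The site $s$ controls the first turn, which controls the second by Lemma 3.4. So $w$ is full, a contradiction. Thus all non-axial vertices are full, and $s$ controls all turns.

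**Case 3:** *$G$ has infinitely many ends.*

Let $T$ be the tree of Proposition 4.3, and view its oriented edges as sites. Every edge is crossed by a member, so these sites are tame by Lemma 3.4. It suffices to show that, for each vertex $v$, the elements of the set $E$ of edges at $v$ control each other. Put $A=G_v$. If $A$ is trivial then $E$ is finite and we are done, so assume that it is not.

There are finitely many $A$-orbits of members $\Lambda$ with $v\in T_\Lambda$. For each of them, the edges in $E_\Lambda=E\cap T_\Lambda$ control each other by Lemma 3.4. The finitely generated group $A\cap G_\Lambda$ acts on $E_\Lambda$ with finitely many orbits. So we can choose finitely many pairs of mutually controlling elements of $E$ whose $A$-translates connect each set $E_\Lambda$.

Let $\Delta$ be the graph with vertex set $E$ whose edges are all $\mathcal G_v$-translates of these pairs. By (c2) it has finitely many $A$-orbits of edges, so it is locally finite. If $\Delta$ is connected we are done, so assume that it is not.

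For a component $K$ of $\Delta$, the stabilizer $A_K$ is finitely generated, hence quasiconvex. The set
$$B(K)=\partial A_K\cup\bigcup_{e\in K}B_e$$
is closed. These sets form a null family. To see this, take shortest representatives $\gamma_n\in A$ of distinct cosets of $A_K$. Then $\gamma_n^{-1}$ accumulates only in $\partial A\setminus\partial A_K$, which misses $B(K)$, so the diameters of $\gamma_nB(K)$ tend to 0.

Every member $\Lambda$ lies in $\partial A$ or in some $B(K)$. If $v\in T_\Lambda$, this follows from (s3), with $K\supset E_\Lambda$. Otherwise $\Lambda$ crosses no edge at $v$, so it lies in one branch or misses all branches.

If $\partial A_K$ had at most two points, the characteristic function of $B(K)$ on $\partial G\setminus\partial A_K$ would therefore contradict inseparability. So each $A_K$ is non-cyclic. Vertices $e_n\in K$ converge to $\eta\in\partial K$ exactly when the branches $B_{e_n}$ do. Hence $\Delta$ is a $\mathcal G_v$-graph for the group $A$.

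As members for $A$, take the components of $\Delta$ together with the old members contained in $\partial A$. The latter form finitely many $A$-orbits, because the sets $\partial G_w$ are pairwise disjoint. The new family is inseparable. Indeed, a continuous function on $\partial A\setminus F$ which is constant on the new members extends to $\partial G\setminus F$ so as to be constant on each $B(K)\setminus F$. The extension is continuous, as in Lemma 2.2, and it is constant on each old member. So it is constant.

Since $A$ is a proper free factor of $G$, induction gives a model $X$ for the action of $\mathcal G_v$ on $\partial A$. Let $e\in K$ and $e'\in K'$ be vertices of $\Delta$. The stabilizer of $e$ in $\mathcal G_v$ is bounded on $K$. It is then bounded on $X$, since a sequence collapsing on $\partial A$ would collapse on $\partial K$. Hence the orbit of $K'$ under it is finite. Its finite index subgroup preserving $K'$ is bounded on $K'$, so the orbit of $e'$ is finite. Thus $e$ controls $e'$. ∎

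## 6. Common finite covers.

In this section $X$ is a connected locally finite graph, identified with its vertex set, and $\mathcal G$ is a closed subgroup of $\mathrm{Aut}(X)$. Vertex stabilizers in $\mathcal G$ are compact and open. We fix torsion-free subgroups $G,G'\le\mathcal G$ acting freely and cocompactly, with $G\in\mathcal C$.

A map $Y\to X$, where $Y\subset X$, is *admissible* if it is the restriction of an element of $\mathcal G$. It is *$r$-admissible* if its restrictions to all sets of diameter at most $r$ are admissible. The set $Y$ has *finite type* if, for some $r$, all $r$-admissible maps on $Y$ are admissible. We say that $\mathcal G$ has finite type if $X$ does.

**6.1 Theorem.** *If $\mathcal G$ has finite type, the elements $g$ for which $gGg^{-1}\cap G'$ has finite index in both $gGg^{-1}$ and $G'$ are dense in $\mathcal G$.*

The automorphism group of a simply connected locally finite complex has finite type, since a map which is locally an automorphism is a covering. So Theorem 6.1 implies Theorem 1.3.

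Let $\Omega(Y)$ be the set of admissible maps on $Y$, modulo composition with elements of $G'$. The stabilizer of $Y$ acts on it on the right. Call a map of finite sets *even* if all its fibres have the same nonzero size. For nonempty finite sets $B\subset B'$, the restriction map $\Omega(B')\to\Omega(B)$ is even. Indeed, the size of each fibre is the index of one pointwise stabilizer in the other.

**6.2 Proposition.** *Let $\mathcal G$ have finite type.*

- (A) *Let $R,R'\subset X$ have disjoint accumulation sets in $\partial X$. For every $u\in\mathcal G$ close enough to 1, some element of $\mathcal G$ agrees with $u$ on $R$ and with the identity on $R'$.*
- (B) *For each nonempty finite $B\subset X$ there are a finite $G$-set $Z$ and an equivariant map $Z\to\Omega(X)$ such that the composition $Z\to\Omega(B)$ is even.*

By (B), each element of $\mathcal G$ agrees on $B$ with some $g$ for which the coset $G'g$ has a finite $G$-orbit. This gives Theorem 6.1. Evenness plays the role of Haar measure in [Wo], and the use of omnipotence below follows [SW]. We need two lemmas, in which $\mathcal G$ is only assumed closed. The first is a variant of an argument of Kitchens [Ki].

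**6.3 Lemma.** *Let $1\ne c\in G$ and $Y=\bigcup_{i\in\mathbb Z}c^iB$, with $B$ finite and nonempty. Then $Y$ has finite type. Moreover, some finite $\langle c\rangle$-set maps equivariantly to $\Omega(Y)$ and evenly onto $\Omega(B)$.*

**Proof:** Put $Y_n=B\cup cB\cup\dots\cup c^nB$. All admissible maps on $Y_n$ have the same number $m_n$ of admissible extensions to $Y_{n+1}$. Restricting the extensions to $cY_n$ shows that $m_n\le m_{n-1}$. So equality holds for all large $n$. For such $n$, a map on $Y_{n+1}$ is admissible whenever its restrictions to $Y_n$ and $cY_n$ are. By induction and compactness, $Y$ has finite type.

Fix a large $n$. Form the directed graph with vertex set $\Omega(Y_n)$ and edge set $\Omega(Y_{n+1})$, in which $\phi$ leads from $\phi|Y_n$ to $\phi c|Y_n$. Its bi-infinite paths are the elements of $\Omega(Y)$, and $c$ acts as the shift. The in-degree and the out-degree are both constant, and hence equal. So the edges can be partitioned into directed cycles. These cycles form the required $\langle c\rangle$-set. ∎

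For the second lemma, let $Y\ne\emptyset$ have finite type. Let $\mathcal H\le\mathcal G$ be an open subgroup which preserves $Y$ and contains its pointwise stabilizer. Let $H\le G\cap\mathcal H$ be finitely generated, with finitely many orbits in $Y$. We make $Y$ a connected graph by joining all points within a suitable fixed distance.

**6.4 Lemma.** *The group $\mathcal H|_Y$ has finite type. Suppose that* (B) *holds for $H\le\mathcal H|_Y$ and every choice of the second subgroup. Then for each nonempty finite $B\subset Y$, some finite $H$-set maps equivariantly to $\Omega(Y)$ and evenly onto $\Omega(B)$.*

**Proof:** By compactness, $\mathcal H$ contains the pointwise stabilizer of a finite set $B_0\subset Y$. So an element of $\mathcal G$ which agrees on $B_0$ with an element of $\mathcal H$ lies in $\mathcal H$. The first assertion follows.

Since $\mathcal H$ is open and $G'\backslash\mathcal G$ is compact, $\Omega(Y)$ is a finite union of $\mathcal H$-orbits, and each group $g^{-1}G'g\cap\mathcal H$ is cocompact in $\mathcal H$. Each orbit is thus the quotient of $\mathcal H|_Y$ by a torsion-free group acting freely and cocompactly on $Y$. We may enlarge $B$ to contain $B_0$, and then distinct orbits have disjoint images in $\Omega(B)$. Apply (B) to each orbit, and take a disjoint union of suitable numbers of copies of the resulting sets. ∎

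**Proof of Proposition 6.2:** We use induction on the complexity of $G$. The case of the trivial group is obvious.

If $G$ is infinite cyclic, (B) follows from Lemma 6.3. For (A), divide $X$ along finitely many edges into two parts, possibly empty, which contain all but finitely many points of $R$ and of $R'$ respectively. If $u$ fixes a large enough finite set, use $u$ on the first part and the identity on the second. The result is in $\mathcal G$ by finite type.

Assume from now on that $G$ is non-cyclic.

**Step 1.** *We may assume that $\mathcal G$ acts, with open stabilizers, on the tree $T$ of a splitting of $G$ whose vertex groups have smaller complexity.*

If $G$ has infinitely many ends, then by [Du] there is a partition of $X$ into two infinite sets, with finitely many edges between them, whose translates do not cross. These translates define $T$, with trivial edge groups in $G$, as in Proposition 4.3.

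If $G$ is one-ended and not a surface group, take the JSJ tree. Elements close to 1 move $\partial X$ uniformly little, so stabilizers are open by (s1).

If $G$ is a closed surface group, vertex stabilizers act on the circle through finite groups, as in Case 1 of Section 5. So the kernel $\mathcal K$ of the action on the circle is open. By Lemma 6.4 with $Y=X$, we may replace $\mathcal G$ by $G\mathcal K$. This group acts through $G$ on the tree dual to a two-sided non-separating simple closed curve. We subdivide each edge by an axial vertex.

In the last two cases $T$ is bipartite, and distinct axial vertices have distinct limit pairs.

**Step 2.** *Decomposition of $X$.*

Let $r\ge\mathrm{diam}\,B$ be a constant witnessing finite type. Vertex stabilizers of $X$ have finite orbits in $T$. So we can assign nonempty finite subtrees $t(x)\subset T$ to the points $x\in X$, equivariantly under $\mathcal G$, so that they cover $T$. Let $T_x$ be the convex hull of all $t(y)$ with $d(x,y)\le r$. For a vertex $v$ and an edge $e=[v,w]$, put
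$$X_v=\{x: v\in T_x\},\qquad X_e=X_v\cap X_w.$$

These sets are nonempty, and $G_v$, $G_e$ act on them with finitely many orbits. Each set of diameter at most $r$ lies in some $X_v$. The unions of the sets $X_w$ on the two sides of an edge $e$ meet in $X_e$. We call these unions the *sides* of $e$. They satisfy the smallness assertion of (s1), in a metric on $X\cup\partial X$. Finite type gives the following.

($*$) *Admissible maps on the sets $X_v$ which agree on the sets $X_e$ define an element of $\mathcal G$.*

Moreover, each $X_v$ has finite type. Indeed, let $\phi$ be $r'$-admissible on $X_v$, with $r'\ge r$ large. For each edge $e$ at $v$, the set $X_e$ is finite or as in Lemma 6.3, so $\phi$ agrees on it with some $g_e\in\mathcal G$. Extend $\phi$ by $g_e$ over the far side of each $e$. The extension is $r$-admissible on $X$, so it lies in $\mathcal G$. By Lemma 6.4, the inductive assumption now applies to the stabilizer of $X_v$ acting on $X_v$.

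**Step 3.** *Proof of* (A).

The set $R\cap R'$ is finite, and $R\setminus R'$ and $R'\setminus R$ have disjoint closures in $X\cup\partial X$. For a finite subtree $T_0$, call the far sides of the edges leaving $T_0$ *outer*. If $T_0$ is large, the outer sides are uniformly small and miss $R\cap R'$. We choose $T_0$ so large that no outer side meets both $R$ and $R'$, and that the following enlargement keeps the accumulation sets disjoint: add to each of $R,R'$ all outer sides which meet it.

The union of the sets $X_e$ with $e\subset T_0$ has finitely many accumulation points. So it can be divided into two parts, one added to each of our sets, still keeping their accumulation sets disjoint. Denote the resulting sets by $R_1,R_1'$.

Let $u$ be close to 1. By induction, for each $v\in T_0$ there is $u_v\in\mathcal G$ equal to $u$ on $R_1\cap X_v$ and to the identity on $R_1'\cap X_v$. These maps agree on each $X_e$ with $e\subset T_0$, since $X_e\subset R_1\cup R_1'$. On an outer side attached at $v$, use $u$ if it meets $R$, the identity if it meets $R'$, and $u_v$ otherwise. By ($*$) we obtain the required element.

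**Step 4.** *In proving* (B), *we may assume that all sets $\Omega(X_e)$ are finite.*

There is nothing to do if the edge groups are trivial. Otherwise, $G_a$ and $G'_a$ are infinite cyclic for each axial vertex $a$, as they act freely and cocompactly on $X_a$. In this step axial vertices carry an orientation, that is, a choice of an end of $X_a$. Let $c_a,c'_a$ be the generators translating towards that end, and let $\|\cdot\|$ denote stable translation length in $X$.

Fix $o\in X$. List the axial vertices as $a_1,a_2,\dots$, with one orientation each, in order of nondecreasing distance $d(o,X_{a_i})$. Let $p_i\in X_{a_i}$ be nearest to $o$. For $p\in X_a$, let $R(a,p)$ be the set of points having a nearest point in $X_a$ within distance $d_0$ of $p$. It does not accumulate at the ends of $X_a$. We can choose the constant $d_0$ so that
$$B\cup X_{a_1}\cup\dots\cup X_{a_{i-1}}\subset R(a_i,p_i)\quad\text{for all } i.$$
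Indeed, the sets $X_a$ are uniform quasi-lines, in finitely many $G$-orbits and with distinct ends, so their projections to each other have uniformly bounded diameter. Also, the ball about $o$ of radius $d(o,p_i)$ contains all $p_j$ with $j<i$, and it projects uniformly close to $p_i$.

There are finitely many $G$-orbits of pairs $(a,p)$. By (A) there is therefore $\rho$ with the following property. Any $u\in\mathcal G$ fixing the $\rho$-ball about $p$ fixes $a$, and some $u'\in\mathcal G$ equals $u$ on $X_a$ and the identity on $R(a,p)$.

By Lemma 6.3 there is then $n\ge1$ such that, for all $(a,p)$, each $g\in\mathcal G$ agrees on this ball with some $h$ whose class in $\Omega(X_a)$ is fixed by $c_a^n$. Taking $u=g^{-1}h$ and passing to $gu'$, we get:

($**$) *Any $g\in\mathcal G$ can be modified, without changing $ga$ or $g|R(a,p)$, so that $gc_a^n=\gamma'g$ on $X_a$ for some $\gamma'\in G'$.*

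Here $\gamma'$ preserves $X_{ga}$, so it is a positive power of $c'_{ga}$, and $\|\gamma'\|=n\|c_a\|$. In particular, the finitely many numbers $\|c_a\|$ and $\|c'_a\|$, for $a$ in one $\mathcal G$-orbit, are commensurable. For each orbit of unoriented axial vertices, choose a common multiple $\ell$ of the numbers $n\|c_a\|$ and $\|c'_a\|$. Let $t_a,t'_a$ be the positive powers of $c_a,c'_a$ of length $\ell$, and put
$$\mathcal I=\{g\in\mathcal G: gt_a=t'_{ga}g\text{ on }X_a\text{ for all }a\},$$
$$\mathcal G^*=\{g\in\mathcal G: gt_a=t_{ga}g\text{ on }X_a\text{ for all }a\}.$$
In both definitions, the condition at $a$ depends only on $g|X_a$.

Given $g\in\mathcal G$, apply ($**$) successively at $(a_1,p_1),(a_2,p_2),\dots$. Each modification achieves the condition defining $\mathcal I$ at one more vertex. It changes nothing on $B$ or on the earlier sets $X_{a_j}$. By compactness, $g$ agrees on $B$ with an element of $\mathcal I$.

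Fix $g_0\in\mathcal I$. Then $\mathcal I=g_0\mathcal G^*$, and the closed subgroup $\mathcal G^*$ contains $G$ and $g_0^{-1}G'g_0$. By the previous paragraph, composition with $g_0$ identifies the set $\Omega(B)$ of the pair $(\mathcal G^*,g_0^{-1}G'g_0)$ with the original one. So it suffices to prove (B) for this new pair.

Property ($*$) holds for $\mathcal G^*$, because each added condition concerns a single $X_a$. The sets $X_v$ still have finite type: for axial $v$ by Lemma 6.3, and for other $v$ by the extension argument of Step 2. Finally, for $g\in\mathcal G^*$ the map $g|X_a$ is determined by its restriction to a fixed finite set. Thus the new sets $\Omega(X_a)$ are finite, and so are their quotients $\Omega(X_e)$.

**Step 5.** *Proof of* (B).

Each $\Omega(X_e)$ is now finite, so it equals $\Omega(B_e)$ for a finite set $B_e\subset X_e$. Choose representatives $v$ of the $G$-orbits of vertices, including one with $B\subset X_v$. By induction and Lemma 6.4, there is a finite $G_v$-set $Z_v$ with an equivariant map to $\Omega(X_v)$ which is even over $\Omega(X_e)$ for all edges $e$ at $v$. Here it suffices to consider finitely many edges, by equivariance. For the distinguished representative we also require evenness over $\Omega(B)$.

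If the edge groups are infinite, we adjust the lengths of their orbits. For an edge $e$ with axial end $a$, put $m_e=[G_a:G_e]$. Let $M$ be sufficiently divisible. Replace $Z_a$ by its product with the quotient $\mathbb Z/M$ of $G_a$. For non-axial $v$, replace $Z_v$ by its product with a finite quotient of $G_v$ in which each $G_e$ has image of order $M/m_e$. Such a quotient exists by (h2), since distinct edges at $v$ have distinct limit pairs. All $G_e$-orbits at both ends of $e$ then have length $M/m_e$.

In either case, take disjoint copies so that all $Z_v$ have the same size, and define $Z_v$ for the other vertices by translation. For each edge $e=[v,w]$, the maps $Z_v\to\Omega(X_e)\leftarrow Z_w$ have fibres of one size, and all $G_e$-orbits in $Z_v$ and $Z_w$ have one length. Hence there is a $G_e$-equivariant bijection $Z_v\to Z_w$ over $\Omega(X_e)$. Choose these bijections equivariantly under $G$.

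Let $Z$ be the $G$-set of all families $(z_v)$, with $z_v\in Z_v$, which are matched by the bijections. Since $T$ is a tree, each projection $Z\to Z_v$ is bijective. Given a family, work outwards from one vertex to represent the images of the $z_v$ by admissible maps which agree on the sets $X_e$. As $G'$ acts freely, these maps are unique up to one common element of $G'$. By ($*$) we get an equivariant map $Z\to\Omega(X)$, and it is even over $\Omega(B)$. ∎

## 7. The proofs of Theorems 1.1 and 1.2.

**Proof of Theorem 1.2:** We prove slightly more. Suppose that the ordered lines of both patterns are invariantly coloured, and that the given homeomorphism $h$ preserves colours. Then the approximating maps can be chosen to preserve colours and to agree with $h$ on any prescribed line.

Identify $\partial G'$ with $\partial G$ by $h$. Let $\mathcal G$ be the group of all homeomorphisms preserving the coloured pattern. It contains $G$ and $G'$, and it has a model $X$ by Theorem 3.2. The group $G'$ acts properly and cocompactly on the triples of distinct points of $\partial X$. Hence it acts properly and cocompactly on $X$, and freely because it is torsion-free.

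Let $\mathcal G^+$ consist of all automorphisms of $X$ whose boundary maps lie in $\mathcal G$. We check that it has finite type, which also implies that it is closed. For large $r$, an $r$-admissible map $\phi:X\to X$ is a self-covering of a simply connected Rips complex of $X$. So it is an automorphism of $X$.

Let $\sigma$ be a geodesic whose ends form a line $\lambda$. Each segment of length $r$ in $\phi\sigma$ lies on a geodesic whose ends form a line of the same colour. There is a uniform bound on the overlap of geodesics belonging to distinct lines. So for large $r$, consecutive segments determine the same ordered line, and this line is $\phi\lambda$. The same argument applies to $\phi^{-1}$, which is $\lfloor r/2\rfloor$-admissible. Thus $\phi\in\mathcal G^+$.

Theorem 6.1 now gives $g_n\to1$ in $\mathcal G^+$, each conjugating a finite index subgroup of $G$ onto one of $G'$. Their boundary maps converge uniformly to the identity. Since the pattern is null, they eventually fix any given ordered line. ∎

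**Proof of Theorem 1.1:** Suppose first that the boundaries are homeomorphic, and identify them. By (j1) this identifies $T$ with $T'$. Colour each arrow by its orbit under the group of all homeomorphisms of the boundary. Conditions (m1)–(m3) are clear, and so is the following.

(m4′) *If $v,v'$ are rigid, some homeomorphism $\partial G_v\to\partial G'_{v'}$ induces a colour preserving bijection of the arrows at $v$ and $v'$ which sends $\alpha$ to $\alpha'$.*

By Lemma 2.2 and the coloured form of Theorem 1.2, (m4′) implies (m4).

Conversely, suppose that a colouring satisfies (m1)–(m3) and (m4′). We argue as in [CMar]. First, the conclusion of (m4′) holds at hanging vertices too. Indeed, the arrows coherent with $\alpha$ form a countable cyclically ordered set. Every colour occurring in it is dense, by minimality of the action of the orientation preserving subgroup of $G_v$. By (m3), a back-and-forth argument gives a colour preserving order isomorphism onto the arrows coherent with $\alpha'$, sending $\alpha$ to $\alpha'$. It extends to a homeomorphism of the Cantor sets. By (m1), this homeomorphism preserves the colours of the opposite arrows as well.

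Start with two arrows of equal colour and work outwards, using (m2) at axial vertices and the above homeomorphisms at the others. We obtain an isomorphism $\phi:T\to T'$ and homeomorphisms $\partial G_v\to\partial G'_{\phi v}$ which agree on the pairs $L_e$. Together with the map of ends of the trees, they define a bijection $h:\partial G\to\partial G'$ carrying halves onto halves.

It remains to check continuity. At a point given by an end of $T$ it follows from (s1). Let $\eta_n\to\eta\in\partial G_v$, with $v$ non-axial. After passing to a subsequence, there are three possibilities.

- All $\eta_n$ lie in $\partial G_v$. Then $h\eta_n\to h\eta$.
- The $\eta_n$ lie in distinct branches $B_{e_n}$ at $v$. Then $L_{e_n}\to\eta$, so $hL_{e_n}\to h\eta$. The branches at $\phi v$ form a null family, so $h\eta_n\to h\eta$.
- All $\eta_n$ lie in one set $B_e\setminus L_e$. Then $\eta\in L_e$, and we may assume that all $\eta_n$ lie on the side of one neighbour $w$ of the axial end of $e$. No branch at $w$ contains both $\eta$ and some $\eta_n$. So, along a subsequence, one of the first two possibilities occurs with $w$ in place of $v$.

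Thus $h$ is a homeomorphism. ∎

## 8. Classification of reflection trees of graphs.

By Lemma 2.4 and Section 3 of [Sw], a disconnected space $\mathcal X^r(X)$ with more than two points is the dense amalgam of the connected spaces $\mathcal X^r(Y)$, where $Y$ runs through the blocks of $X$. It determines, and is determined by, the set of their homeomorphism types. If a block is a circle, so is its reflection tree.

We may therefore assume that $X$ is a block other than a circle. Divide each essential edge of $X$ into three, obtaining a simplicial graph $\Gamma$. The right angled Coxeter group $W_\Gamma$ is hyperbolic, one-ended and not virtually a surface group. Its boundary is $\mathcal X^r(X)$ by [Sw], Theorem 1.1.

*The Tutte tree.*

Tutte's decomposition [Tu] of $\Gamma$ along separating pairs of vertices is described by a computable finite bipartite tree $\mathcal T(X)$. Its nodes are *hinges*, which are certain separating pairs, and *torsos*. A torso is a cycle or a 3-connected simple graph on a subset of the vertices of $\Gamma$, and each hinge adjacent to it is one of its edges. Owing to the subdivision, every edge of a 3-connected torso is a hinge.

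In this language, the main result of [DT] (Theorem 3.37) says that $\mathcal T(X)$ is the quotient of the JSJ tree of $W_\Gamma$. Hinges, cycles and 3-connected torsos correspond to axial, hanging and rigid vertices respectively. Each vertex group is generated by the corresponding vertices of $\Gamma$, and each edge group is the infinite dihedral group of its hinge. In particular, $W_\Gamma$ is virtually in $\mathcal C$.

*Comparing 3-connected torsos.*

The group $W_Z$ of a 3-connected torso $Z$ is the free product of copies of $\mathbb Z/2$ indexed by the vertices of $Z$. Let $C_Z$ be the set of ends of its Cayley tree. For an edge $zz'$ of $Z$, the lines *of type* $zz'$ are the pairs of ends of the paths labelled alternately by $z$ and $z'$. A colouring of the edges of $Z$ colours these lines.

For a finite subtree $F$ of the Cayley tree, let $Z_F$ be the following graph. Its vertices are the edges leaving $F$. It has one edge for each line passing through $F$, joining the two exits of this line. These are among the graphs in the inverse system of [Sw], Section 2. The vertices of $Z_F$ give a clopen partition of $C_Z$, and we say that $F$ *carries* every coarsening of this partition.

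Let $Y,Z$ be 3-connected torsos with coloured edges, and let $m$ be the number of edges of $Y$. A *placement* of $Y$ in $Z$ is a clopen partition $(M_y)$ of $C_Z$, indexed by the vertices of $Y$, with two properties.

- (p1) For $y\ne y'$, exactly one line joins $M_y$ to $M_{y'}$ if $yy'$ is an edge, and no line does otherwise. This line *represents* $yy'$, and it has the colour of $yy'$.
- (p2) The partition is carried by a subtree with at most $2m$ vertices.

Two placements are *$y$-adjacent* if their sets $M_y$ are complementary and each edge of $Y$ at $y$ is represented by the same line in both. Their carriers then meet or are joined by an edge.

There are finitely many placements up to the action of $W_Z$. Repeatedly discard those which, for some $y$, have no $y$-adjacent placement left, and call the survivors *stable*. Write $(Y,e)\approx(Z,e')$ if some stable placement represents the edge $e$ by a line of type $e'$. This relation is decided by a finite computation.

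**8.1 Lemma.** *We have $(Y,e)\approx(Z,e')$ if and only if some homeomorphism $C_Y\to C_Z$ identifies the coloured line patterns and sends a line of type $e$ to a line of type $e'$.*

**Proof:** Start with a stable placement. Working outwards, assign stable placements to all vertices of the Cayley tree of $W_Y$, so that those at the ends of an edge labelled $y$ are $y$-adjacent. Along each ray we get a strictly decreasing sequence of clopen sets. They lie in finitely many $W_Z$-orbits, so they shrink to a point. This defines a homeomorphism $C_Y\to C_Z$.

Along a path labelled alternately by $y$ and $y'$, the edge $yy'$ is always represented by the same line. So lines are sent to lines of the same colour. Each line of $C_Z$ is split by one of the chosen placements, so every line arises in this way.

Conversely, take a homeomorphism as in the statement, and consider the images of the partitions given by single vertices of the Cayley tree of $W_Y$. They satisfy (p1), and neighbouring vertices give adjacent partitions. So it suffices to verify (p2).

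Let $M\subset C_Y$ be the set of ends on one side of an edge. We first note that if $M$ is divided into nonempty clopen sets $M',M''$, then at least two lines join $M'$ to $M''$. Indeed, let $s$ be the reflection in that edge. Every line through the edge is $s$-invariant. So the number of lines split by $M'\cup sM'$ is twice the number joining $M'$ to $M''$. It is also at least 3, by inseparability.

Now let $F$ be a smallest subtree carrying one of our image partitions $(M_y)$. We may assume that $F$ is not a single vertex. Label each vertex of $Z_F$ by the index $y$ of the set containing it. If $t\in F$ has degree at most 2 in $F$, the vertices of $Z_F$ at $t$ span a copy of $Z$ with at most two vertices removed. This copy is connected.

We claim that it bears at least two labels. For a leaf $t$ this follows from the minimality of $F$. Suppose that $t$ has degree 2 and bears only the label $y$. Then $C_Z\setminus M_y$ falls into two parts, on the two sides of $t$. Both are nonempty, since each side contains a leaf, and at most one line joins them. This contradicts the observation above.

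Hence each vertex $t$ of degree at most 2 provides a line which represents an edge of $Y$ and meets $F$ only in $t$. There are therefore at most $m$ such vertices. A finite tree has fewer branch vertices than leaves, so $F$ has at most $2m$ vertices. ∎

A colouring of the edges of $\mathcal T(X)$ colours the edges of each 3-connected torso.

**8.2 Theorem.** *Let $X,X'$ be blocks other than circles. Then $\mathcal X^r(X)\cong\mathcal X^r(X')$ if and only if the edges of $\mathcal T(X)$ and $\mathcal T(X')$ can be coloured so that some colour occurs in both trees and any edges $e$ of $\mathcal T(X)$ and $e'$ of $\mathcal T(X')$ of equal colour satisfy the following.*

1. *Each colour occurs equally often at the hinge of $e$ and at the hinge of $e'$.*
2. *Either the torsos $Y,Y'$ of $e,e'$ are cycles at which the same colours occur, or they are 3-connected and $(Y,e)\approx(Y',e')$.*

**Proof:** The dihedral stabilizer of an edge of the JSJ tree exchanges its two arrows. So colourings of arrows which are invariant under the Coxeter groups are the same as colourings of the edges of the Tutte trees, and (m1) holds for all of them. The edges at an axial vertex correspond bijectively to the edges at its hinge, so (m2) is condition 1. By Lemma 8.1, (m3) and (m4′) together amount to condition 2.

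Apply the proof of Theorem 1.1 to torsion-free finite index subgroups. It shows that such a colouring yields a homeomorphism. It also shows that a homeomorphism yields a colouring satisfying these conditions which is invariant under all homeomorphisms of the boundary, and in particular under both Coxeter groups. ∎

There are finitely many colourings up to renaming the colours, and each is tested by a finite computation. Together with the reduction to blocks, this proves Theorem 1.4.

## References

[BK] H. Bass, R. Kulkarni, *Uniform tree lattices*, J. Amer. Math. Soc. 3 (1990), 843–902.

[BM] M. Bestvina, G. Mess, *The boundary of negatively curved groups*, J. Amer. Math. Soc. 4 (1991), 469–481.

[BW] H. Bigdely, D. Wise, *Quasiconvexity and relatively hyperbolic groups that split*, Michigan Math. J. 62 (2013), 387–406.

[Bo] B. Bowditch, *Cut points and canonical splittings of hyperbolic groups*, Acta Math. 180 (1998), 145–186.

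[BS] M. Bridson, S. Shepherd, *Leighton's theorem: extensions, limitations and quasitrees*, Algebr. Geom. Topol. 22 (2022), 881–917.

[CaM] M. Carrasco, J. Mackay, *Conformal dimension of hyperbolic groups that split over elementary subgroups*, Invent. Math. 227 (2022), 795–854.

[CMac] C. Cashen, N. Macura, *Line patterns in free groups*, Geom. Topol. 15 (2011), 1419–1475.

[CMar] C. Cashen, A. Martin, *Quasi-isometries between groups with two-ended splittings*, Math. Proc. Cambridge Philos. Soc. 162 (2017), 249–291; arXiv:1601.07147.

[DT] P. Dani, A. Thomas, *Bowditch's JSJ tree and the quasi-isometry classification of certain Coxeter groups*, J. Topol. 10 (2017), 1066–1106.

[DD] W. Dicks, M. Dunwoody, Groups Acting on Graphs, Cambridge University Press, 1989.

[Du] M. Dunwoody, *Cutting up graphs*, Combinatorica 2 (1982), 15–23.

[HL] P. Haïssinsky, Y. Luo, *Quasisymmetric universality, quasi-isometric classification and topological rigidity of Kleinian groups*, arXiv:2608.12287.

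[HS] N. Hoda, J. Świątkowski, *Trees of graphs as boundaries of hyperbolic groups*, arXiv:2312.15827.

[KK] M. Kapovich, B. Kleiner, *Hyperbolic groups with low-dimensional boundary*, Ann. Sci. ENS 33 (2000), 647–669.

[Ki] B. Kitchens, *Expansive dynamics on zero-dimensional groups*, Ergodic Theory Dynam. Systems 7 (1987), 249–261.

[Kr] B. Krön, *Cutting up graphs revisited – a short proof of Stallings' structure theorem*, Groups Complex. Cryptol. 2 (2010), 213–221.

[Le] F. T. Leighton, *Finite common coverings of graphs*, J. Combin. Theory Ser. B 33 (1982), 231–238.

[LT] L. Louder, N. Touikan, *Strong accessibility for finitely presented groups*, Geom. Topol. 21 (2017), 1805–1835.

[MS] A. Martin, J. Świątkowski, *Infinitely-ended hyperbolic groups with homeomorphic Gromov boundaries*, J. Group Theory 18 (2015), 273–289.

[SW] S. Shepherd, D. Woodhouse, *Quasi-isometric rigidity for graphs of virtually free groups with two-ended edge groups*, J. Reine Angew. Math. 782 (2022), 121–173.

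[Sw] J. Świątkowski, *Reflection trees of graphs as boundaries of Coxeter groups*, arXiv:1905.07602.

[TT] A. Taam, N. Touikan, *On the quasi-isometric rigidity of graphs of surface groups*, arXiv:1904.10482.

[Tu] W. T. Tutte, Connectivity in Graphs, University of Toronto Press, 1966.

[Wi] D. Wise, The Structure of Groups with a Quasiconvex Hierarchy, Annals of Mathematics Studies 209, Princeton University Press, 2021.

[Wo] D. Woodhouse, *Revisiting Leighton's theorem with the Haar measure*, Math. Proc. Cambridge Philos. Soc. 170 (2021), 615–623.
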